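# The Eisenbud–Goto conjecture for simplicial toric varieties of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simplicial projective toric variety whose degree exceeds an absolute constant satisfies the Eisenbud–Goto inequality reg ≤ deg − codim. There is no hypothesis on dimension, codimension, singularities or characteristic. Up to cones, the inequality therefore has at most finitely many simplicial exceptions. In large degree, equality can occur only for hypersurfaces and (cones over) curves. As an application, we prove the sumset structure bound proposed by Granville, Smith and Walker for simplices of large volume.

## 1. Introduction

Let $e_1,\dots,e_d$ be the standard basis of $\mathbb Q^d$. Let $A$ be a finite set of rational points of the simplex $\operatorname{conv}(e_1,\dots,e_d)$, none of them a vertex. Let $S$ be the monoid and $M$ the group generated by $A\cup\{e_1,\dots,e_d\}$. Put
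$$G=M/\mathbb Z^d,\qquad \Delta=|G|,\qquad c=|A|.$$
For any field $\Bbbk$, the ring $\Bbbk[S]$ is the coordinate ring of a projective toric variety, not necessarily normal, of dimension $d-1$, codimension $c$ and degree $\Delta$. These varieties are called *simplicial*.

A coordinate is *unused* if it vanishes on $A$. The variety is then a cone, and deleting that coordinate preserves $c$, $\Delta$ and the Castelnuovo–Mumford regularity.

The Eisenbud–Goto conjecture [EG] predicts
$$\operatorname{reg}\Bbbk[S]\le\Delta-c.\tag{EG}$$
McCullough and Peeva [MP] disproved the conjecture for general varieties. For toric varieties it is open [S, CH], even in the simplicial case [BEN, GGG].

### Previous results

The inequality (EG) is known for:

- curves [GLP, N2] and Cohen–Macaulay rings [EG];
- codimension two [PS];
- smooth varieties [HH] and seminormal rings [N1];
- varieties of dimension at least three with one singular point [GGG].

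See [BEN] for a few further cases.

For arbitrary $A$, Hoa and Stückrad [HS] proved $\operatorname{reg}\Bbbk[S]\le c(\exp G-1)$, which gives (EG) when $c\exp G\le\Delta$. They also bounded the reduction number by $\Delta-c$, and deduced a regularity bound of order $d(\Delta-c)$. So the general bounds lose a factor of the codimension or the dimension. The defining ideal is known to be generated in degree at most $\max\{2,2(\Delta-c)-1\}$ [HHS].

### New results

**Theorem 1.** *There is an absolute, effectively computable constant $\Delta_0$ such that the following hold for all $\Bbbk$, $d$ and $A$ with $\Delta\ge\Delta_0$.*

1. $\operatorname{reg}\Bbbk[S]\le\Delta-c$.
2. *If $d\ge3$, $c\ge2$ and no coordinate is unused, then $\operatorname{reg}\Bbbk[S]\le\Delta-c-1$.*

Both bounds are attained for infinitely many $\Delta$ (§6).

**Corollary 2.** *Over all dimensions together, at most finitely many sets $A$ without unused coordinates violate (EG).*

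**Corollary 3.** *Let $X\subset\mathbb Z^D$ be finite, with $X-X$ generating $\mathbb Z^D$. Suppose its convex hull is a simplex, and $V=D!\operatorname{vol}(\operatorname{conv}X)\ge\Delta_0$. Then for all $n\ge V-|X|+D+1$, the size of the $n$-fold sumset $nX$ equals the value of its Khovanskii polynomial, and*
$$nX=\bigcap_{v\text{ a vertex}}\bigl(nv+\mathbb N(X-v)\bigr).$$
*Here $\mathbb N(X-v)$ is the monoid generated by $X-v$.*

Granville, Smith and Walker [GSmW] guessed that this set identity holds for $n\ge V$, for any convex hull. The best general bound for simplices was about $(D+1)V$ [CG, GShW].

The constant $\Delta_0$ is far too large for a computer check. We do not settle the finitely many remaining simplicial cases, or the non-simplicial conjecture.

### Method

We follow the strategy used by Blum-Smith, Crane, Guzman, Menenses and Song-Hurewitz [BCGMS, §3] to bound degrees of rational invariants. A lattice of relations of index $\Delta$ has at most one successive minimum comparable to $\Delta$. Its short vectors determine an *integer* linear form lifting the defining congruence. The desired bound then has a margin proportional to $\Delta$, unless the coefficients of that form are as small as possible.

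Their use of Minkowski's second theorem costs the factorial of the rank, which we cannot afford. Lemma 9 is a rank-free substitute, proved by Fourier analysis in the style of rectification arguments [GR]. We apply it to the generators occurring with high multiplicity in an extremal syzygy. Lemma 10 provides the margin unless some coefficient equals $\pm1$, and that case is handled by an exact count. Working class by class in $G$, and exchanging congruent subsums, go back to [HS, N2].

## 2. Extremal solutions

In §§2–5 we assume that $d\ge3$, $c\ge2$, and no coordinate is unused.

Vectors are compared coordinatewise. The *mass* of $z$ is $|z|=\sum z_i$, which is an integer for $z\in M$. We write $\{z\}$ for the coordinatewise fractional part, and $\equiv$ for congruence modulo $\mathbb Z^d$. Since $A\subset[0,1)^d$, we also regard $A$ as a subset of $G\setminus\{0\}$. Put
$$N=|G\setminus A|=\Delta-c .$$

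We use two elementary facts.

- **(F1)** If $z\equiv z'$, $z_i<1$ and $z'_i\ge0$, then $z_i\le z'_i$. In particular, if $a\in A$ and $a\equiv z'\ge0$, then $a\le z'$.
- **(F2)** The nonnegative vectors of a nonzero class of $G$ all dominate their common fractional part, which has mass at least $1$.

A *sequence* $u$ is a finite multiset of elements of $A$, written multiplicatively. Its sum is $\bar u$, so its length is $|\bar u|$. Congruences between sequences refer to their sums.

The ring $\Bbbk[S]$ is finite over $R=\Bbbk[\mathbb N^d]$, so its regularity can be computed over $R$. The Koszul complex gives
$$\operatorname{Tor}^R_j(\Bbbk[S],\Bbbk)_b=\widetilde H_{j-1}(C_b;\Bbbk),\qquad C_b=\Bigl\{F\subseteq\{1,\dots,d\}: b-\sum_{i\in F}e_i\in S\Bigr\}.$$
Fix $b\in S$ and $j\ge0$ such that this group is nonzero and $\operatorname{reg}\Bbbk[S]=|b|-j$.

A *solution* is a sequence $u$ with $\bar u\equiv b$ and $\bar u\le b$. A coordinate $i$ is *tight* for $u$ if $\bar u_i=b_i$, and *slack* otherwise. The faces of $C_b$ are exactly the subsets of slack sets of solutions.

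Call a solution *extremal* if its slack set is a facet of $C_b$ and its sum is minimal, in the coordinatewise order, among sums of solutions. Every facet is the slack set of an extremal solution.

**(E1)** *Every coordinate is tight for some extremal solution. Hence no solution is slack everywhere.*

Otherwise some vertex lies in every facet. Then $C_b$ is a cone and has no reduced homology.

**(E2)** *An extremal solution has no nonempty subsequence congruent to $0$, and no subsequence of length at least $2$ congruent to an element of $A$.*

Deleting the former, or replacing the latter by that element, would decrease the sum, by (F1). In particular, extremal solutions have length less than $\Delta$.

**(E3)** *Let $u$ be extremal, let $u'$ be a subsequence, and let $x$ be a sequence with $x\equiv u'$. Put $\rho=\bar u'+b-\bar u$. Suppose that every $i$ satisfies $\bar x_i\le\bar u'_i$ or $\bar x_i<\rho_i$. Then no coordinate with $\bar x_i<\rho_i$ is tight for $u$.*

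Replacing $u'$ by $x$ gives a solution. Its slack set contains that of $u$, and contains every $i$ with $\bar x_i<\rho_i$. But the slack set of $u$ is a facet.

## 3. Preliminary estimates

**Lemma 4** (Beck–Fiala [BF]). *If $n$ is a power of $2$, any sequence $u$ splits into $n$ pieces, possibly empty, whose sums differ from $\bar u/n$ by at most $2$ in each coordinate.*

*Proof.* Give each term a coefficient in $[-1,1]$, initially $0$. Call a term free if its coefficient is not $\pm1$. Call a coordinate active if the free terms sum to more than $1$ there.

While free terms remain, they outnumber the active coordinates. So we can vary the free coefficients, keeping the active coordinates of the weighted sum at zero, until another coefficient reaches $\pm1$. Once a coordinate is inactive, it changes by at most $2$ in total. The final signs split $u$ into halves with error at most $1$. Repeated halving has error at most $1+\frac12+\dots\le2$. ∎

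**Lemma 5.** *A sequence with no nonempty zero-sum subsequence in $G$, and with all multiplicities at most $m$, has length at most $3\sqrt{m\Delta}$.*

*Proof.* For such a sequence $v$, let $f(v)$ count the classes of its nonempty subsequences. We use two published facts:

- $f(v)\ge\sum f(v_k)$ for disjoint subsequences $v_k$ [GH, Theorem 5.3.1];
- $f(v)\ge\ell^2/9$ if $v$ consists of $\ell$ distinct elements [O].

Split a sequence of length $\ell$ into at most $m$ sets. Cauchy–Schwarz gives $\Delta\ge\ell^2/(9m)$. ∎

Put $w_i=\max_{a\in A}a_i\in(0,1)$ and $\sigma=\sum_iw_i$. The next lemma makes our estimates independent of $c$ and $d$.

**Lemma 6.** $\sigma=O(\log^2\Delta)$.

*Proof.* Choose $a\in A$ with $a_i=w_i$. Put $z^i=a$ if $w_i\le\frac12$, and otherwise put $z^i=\lfloor\frac1{2(1-w_i)}\rfloor(a-e_i)$. Then $z^i\in M$, $\|z^i\|_1\le1$, and $\omega_i:=|z^i_i|\in[w_i/4,1/2]$.

Let $\Omega=\sum\omega_i$ and $k=\lfloor\sqrt{\Omega/2}\rfloor$. Choose $i_1,\dots,i_k$ independently, taking $i$ with probability $\omega_i/\Omega$. Then
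$$\mathbb E\sum_{p\ne r}|z^{i_r}_{i_p}|/\omega_{i_p}\le k^2/\Omega\le\tfrac12 .$$
Fix a choice for which this sum is at most $\frac12$. Its indices are necessarily distinct. The matrix $(z^{i_r}_{i_p})_{p,r}$ is strictly diagonally dominant, and its rows have $\ell_1$-norm at most $\frac34$. So its determinant is nonzero and has absolute value at most $(3/4)^k$.

The columns lie in a coordinate projection of $M$, which contains $\mathbb Z^k$ with index at most $\Delta$. Hence $(3/4)^k\ge1/\Delta$. Finally, $\sigma\le4\Omega\le8(k+1)^2$. ∎

**Lemma 7.** *If $\Delta$ is large and $H$ is a proper subgroup of $G$, then $|G\setminus(H\cup A)|\ge\Delta/9$. In particular $N\ge\Delta/9$.*

*Proof.* Let $G_{ik}$ be the subgroup of classes that are integral outside coordinates $i,k$. It is proper, because $d\ge3$ and all coordinates are used. Since masses are integers, the subgroups for different pairs meet trivially. So at most one has order greater than $\sqrt\Delta$.

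If $a,a'\in A$ and $a+a'\equiv0$, then $a+a'=e_i+e_k$ for some $i\ne k$. Thus $a\in G_{ik}$ and $w_i,w_k\ge\frac12$. There are at most $2\sigma^2$ such pairs $\{i,k\}$.

Two proper subgroups cover at most $\frac34$ of a group. Removing $H$ and these $G_{ik}$ therefore leaves a set of size at least $\Delta/4-2\sigma^2\sqrt\Delta$. It is closed under negation, and at most half of it lies in $A$. Now apply Lemma 6. ∎

The next lemma is a quantitative relative of Uspensky's theorem on Beatty sequences. We write $\|\cdot\|$ for distance to the nearest integer.

**Lemma 8.** *Suppose $\alpha\in A$ has all coordinates positive. For every $n\ge1$, at least $10^{-6}n$ integers $s\in[1,n]$ satisfy $\{-s\alpha\}\notin A$.*

*Proof.* Let $\beta_1\ge\beta_2$ be the two smallest coordinates. Then $\beta_1<\frac12$ and $\beta_1+\beta_2\le\frac23$. Put $\ell=\max(1,\lfloor\min(n/2,1/(8\beta_2))\rfloor)$, so that $\ell\beta_r\ge\min(n\beta_r,1)/16$ for $r=1,2$.

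If $\ell\beta_1\le\frac12$, put $s_0=\ell$. Otherwise $\ell\ge2$ and $\ell\beta_2\le\frac18$. In that case let $s_0\le\ell$ be the largest positive integer with $\{s_0\beta_1\}\in[\frac14,\frac34)$. Steps of size $\beta_1$ cannot jump over this interval. So $s_0$ exists, and $(\ell-s_0)\beta_1<1\le4s_0\beta_1$, which gives $s_0>\ell/5$.

In both cases,
$$\{s_0\beta_r\}\ge\min(n\beta_r,1)/80,\qquad \{s_0\beta_1\}+\{s_0\beta_2\}\le7/8 .$$
Divide the two-dimensional torus into $10^4$ equal squares. By pigeonhole and subtraction, at least $10^{-6}n$ integers $k\in[0,n/100]$ have $\|k\beta_r\|\le1/100$ for both $r$. They also have $\|k\beta_r\|\le n\beta_r/100$.

For $s=s_0+k\le n$, both $\{s\beta_r\}$ are therefore positive, and their sum is less than $1$. So $\{-s\beta_1\}+\{-s\beta_2\}>1$, whereas elements of $A$ have mass $1$. ∎

## 4. Lifting congruences to an integer linear form

**Lemma 9.** *Let $B$ generate a finite abelian group $H$, and let $1\le Q\le|H|/6$. Suppose some element of $H$ is not a sum of at most $|H|/Q$ elements of $B$. Then there are an abelian group $\Gamma$ generated by elements $\hat a$ $(a\in B)$, homomorphisms $\pi:\Gamma\to H$ and $t:\Gamma\to\mathbb Z$, and an integer $\mu\ge1$, such that:*

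1. *$\pi(\hat a)=a$, and $t_a:=t(\hat a)$ satisfies $|t_a|\le10^3Q^3$;*
2. *$|\ker t|=\mu$ and $t(\Gamma)=\mu\mathbb Z$;*
3. *$\ker\pi=\mathbb Z\lambda$, where $t(\lambda)=|H|$.*

Note that by (2), $[\Gamma:\mathbb Z\gamma]=|t(\gamma)|$ whenever $t(\gamma)\neq0$.

*Proof.* Put $B_0=B\cup\{0\}$ and $D=\lfloor|H|/(6Q)\rfloor\ge|H|/(12Q)$. The sumsets $nB_0$ are proper and strictly increasing for $n\le6D$. Choose $D\le n<2D$ such that $Y=nB_0$ satisfies $|(Y+B_0)\setminus Y|\le|H|/D$. Then $|Y|\ge D$ and $Y+Y+Y\ne H$.

For a character $\chi:H\to\mathbb R/\mathbb Z$, put $F(\chi)=\sum_{y\in Y}e^{2\pi i\chi(y)}$. Fourier inversion at a point outside $Y+Y+Y$, followed by Parseval, gives
$$|Y|^3\le|H|\,|Y|\max_{\chi\ne0}|F(\chi)|.$$
Choose $\chi\ne0$ with $|F(\chi)|\ge D^2/|H|$. Comparing $Y$ with $Y+a$ gives $4\|\chi(a)\|\,|F(\chi)|\le2|H|/D$. So each $\chi(a)$ has a real lift $\theta_a$ with $|\theta_a|\le864Q^3/|H|$.

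Let $\Gamma\subset H\times\mathbb R$ be generated by the elements $\hat a=(a,\theta_a)$. Let $\pi$ and $\theta$ be its two projections, and let $o$ be the order of $\chi$. Then $\theta(\Gamma)=g\mathbb Z$ with $g\ge1/o$. The group $\ker\theta$ embeds in $\ker\chi$, so its order $\mu$ is at most $|H|/o\le g|H|$. Thus $t=\mu\theta/g$ satisfies (1) and (2).

Finally, $\ker\pi$ embeds in $g\mathbb Z$ and has index $|H|$ in $\Gamma$. This gives (3). ∎

**Lemma 10.** *In Lemma 9, suppose that $B\subseteq A$, $H\subseteq G$ and $|H|>2\mu^2$. Let $B'\subseteq B$ be a nonempty set of elements with $t_a>0$, and put*
$$\kappa=\sum_i\max_{a\in B'}\frac{a_i}{t_a}.$$
*Then $\kappa\le1$. Moreover $\kappa\le0.99$ unless $t_a=1$ for some $a\in B'$.*

*Proof.* Let $\alpha\in B'$ have the least value $t_\alpha=k\mu$. In each coset of $\mathbb Z\hat\alpha$, keep only the element of $B'$ with least $t$-value. A discarded $a'$ satisfies $\hat a'=\hat a+l\hat\alpha$, with $a$ kept and $l\ge1$. Then $a'\le a+l\alpha$ by (F1), while $t_{a'}=t_a+lt_\alpha$. So discarding does not change $\kappa$.

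At most $k\mu$ elements remain, with at most $\mu$ at each value of $t$. Therefore
$$\kappa\le\sum_{a\text{ kept}}\frac1{t_a}\le\frac1k+\dots+\frac1{2k-1}.$$
This is at most $1$, and at most $5/6$ if $k\ge2$.

It remains to treat $k=1$, $\mu\ge2$. Suppose $n$ elements have $t_a=\mu$, and let $\nu\le n$ be the mass of their coordinatewise maximum. Then $\mu\kappa\le\nu+(\mu-n)/2$. If $n\le\mu/2$, this gives $\kappa\le3/4$. So assume $n>\mu/2$. We have $\kappa\le1-(n-\nu)/\mu$.

Any two of these $n$ elements satisfy $\mu a\equiv\mu a'\not\equiv0$. By (F2), $|\min(a,a')|\ge1/\mu$, so $n-\nu\ge1/\mu$. This suffices for $\mu\le10$.

For $\mu\ge11$, consider the $\binom n2$ sums $\hat a+\hat a'$ of distinct elements. They take at most $\mu$ values. So some value is taken by $p\ge n(n-1)/(2\mu)\ge(\mu-1)/8$ pairs, and these pairs are disjoint. The $p$ vectors $a+a'$ have mass $2$ and lie in one nonzero class. By (F2), their coordinatewise maximum has mass at most $p+1$. Hence $n-\nu\ge p-1\ge(\mu-9)/8>\mu/100$. ∎

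## 5. Proof of Theorem 1(2)

Suppose for a contradiction that $|b|-j\ge N$. All estimates below hold once $\Delta$ exceeds an absolute constant, and all implied constants are absolute and effective.

Let $K$ be the least power of $2$ with $K\ge\log^{12}\Delta$. Put
$$P=K^{10},\qquad\eta=\Delta/K^2,\qquad\delta=3/\sqrt K,\qquad E=\Delta/\log^4\Delta .$$
Every fixed power of $K$ is $o(\sqrt\Delta)$. By Lemma 6, $\delta\Delta\sigma=O(E)$.

A term of an extremal solution is *heavy* if its multiplicity is at least $\Delta/K$, and *light* otherwise. By Lemma 5, the light part has length at most $\delta\Delta$.

Call a coordinate $i$ *significant* if $b_i>2\delta\Delta w_i$. The other coordinates contribute $O(E)$ to $|b|$. Since $|b|\ge N\ge\Delta/9$, significant coordinates exist.

Let $\mathcal U$ be the set of extremal solutions having a significant tight coordinate. We call such a coordinate an *anchor* of the solution. By (E1), $\mathcal U\neq\emptyset$. If $u\in\mathcal U$ has heavy part $h$ and anchor $i$, then
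$$\bar h_i>\delta\Delta w_i.\tag{1}$$

Let $B$ be the set of heavy terms of members of $\mathcal U$, and let $H=\langle B\rangle\subseteq G$. Each $a\in B$ satisfies
$$a\le(K/\Delta)\,b.\tag{2}$$
It also has order greater than $\Delta/K$, by (E2). So $[G:H]<K$.

### Step 1. The heavy terms lift

*We claim that some element of $H$ is not a sum of at most $\Delta/K^3$ elements of $B$.*

Suppose otherwise. Take $u\in\mathcal U$ and split it into $K$ pieces by Lemma 4. Since $[G:H]<K$, some nonempty collection of pieces has union $u'$ with class in $H$. Choose $x\equiv u'$ over $B$ of length at most $\Delta/K^3$. Then
$$\bar x_i\le b_i/K^2,\qquad\rho_i\ge b_i/K-2 .$$
If $b_i<K^2/2$, then $\bar x_i\le\bar u'_i$ by (F1). Otherwise $\bar x_i<\rho_i$. By (E3), every tight coordinate of $u$ has $b_i<K^2/2$.

Now let $i$ be an anchor of $u$. By (1), $a_i>0$ for some $a\in B$. Write $-a\equiv x'$, with $x'$ over $B$ of length at most $\Delta/K^3$. Then $a_i+\bar x'_i$ is a positive integer, and it is at most $2b_i/K^2<1$. This contradiction proves the claim.

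Apply Lemma 9 with $Q=K^3$. We get $|t_a|\le P$, and hence $\mu\le P$. Also $t_a\ne0$, since $a$ has order greater than $\mu$. Split $B=B_+\cup B_-$ according to the sign of $t_a$. For a sequence $z$ over $B$, let $\hat z\in\Gamma$ be the sum of the lifts of its terms. We record three consequences.

**Short representations.** *If $B_+\ne\emptyset$ and $t(\gamma)\ge P^2$, then $\gamma=\hat z$ for some sequence $z$ over $B$ of length at most $3t(\gamma)$.*

Take $\alpha\in B_+$. The group $\Gamma/\mathbb Z\hat\alpha$ has order at most $P$. So $\gamma=\hat z_0+k\hat\alpha$ with $z_0$ of length less than $P$. Applying $t$ gives $0\le k\le t(\gamma)+P^2$.

**Signs.** For $a,a'\in B$ we have
$$\mu(t_{a'}\hat a-t_a\hat a')=0.\tag{3}$$
The coefficients here have size at most $P^2$. By (E2), the heavy terms of any one $u\in\mathcal U$ therefore all have the same sign. Call $u$ *positive* or *negative* accordingly, and put $T(u)=|t(\hat h)|$, where $h$ is its heavy part. Then
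$$\Delta/K\le T(u)\le P\Delta.$$
Let $T_\pm$ be the maximum of $T(u)$ over solutions of the given sign, or $0$ if there are none. Replacing $(t,\lambda)$ by $(-t,-\lambda)$ interchanges the signs.

**Small coordinates.** Call $i$ *small* if $b_i<\sqrt\Delta$, and *large* otherwise. By (3), $\mu(t_{a'}a_i-t_aa'_i)$ is an integer. For small $i$, (2) shows that its absolute value is less than $1$, so it vanishes. Hence there is a real number $r_i$ with
$$\bar z_i=r_i\,t(\hat z)\quad\text{for every sequence $z$ over $B$}.\tag{4}$$
If $B_+\ne\emptyset$, then $r_i\ge0$. If both signs occur, then $r_i=0$.

### Step 2. An extremal solution excludes an interval of generators

Let $u\in\mathcal U$ be positive, with heavy part $h$ and a heavy term $\alpha$. Put $n=K^{14}$ and $n_0=4K^{12}$. Split the light part of $u$ into $n$ pieces by Lemma 4.

Given any $n_0$ pieces, consider their $n_0+1$ partial sums in $G$. Translate the progression $\{0,\alpha,\dots,\lfloor\Delta/n_0\rfloor\alpha\}$ by each of them. Two translates must meet. So some nonempty collection of these pieces has union $y\equiv p\alpha$ with $|p|\le\Delta/n_0$.

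We have $p\ge0$, since otherwise $y\alpha^{-p}$ contradicts (E2). Call $y$ a *block*, and put $\hat y=p\hat\alpha$. Then $0\le t(\hat y)\le\eta/4$.

Repeating this, group all but fewer than $n_0$ of the pieces into disjoint blocks $y_1,\dots,y_l$, with $l\ge1$. Put
$$T^*(u)=T(u)+\sum_{k=1}^l t(\hat y_k)\ge T(u).$$

**Claim.** *If $\gamma\in\Gamma$ and $\eta\le t(\gamma)\le T^*(u)-\eta$, then $\pi(\gamma)\notin A\cup\{0\}$.*

*Proof.* Suppose $\pi(\gamma)=a\in A\cup\{0\}$. Choose $k\le l$ maximal such that
$$\tau:=t(\gamma)-t(\hat y_1+\dots+\hat y_k)\ge\eta/2 .$$
Then $k\ge1$. If $k<l$, then $\tau<3\eta/4$. If $k=l$, then $\tau\le T(u)-\eta$. Since $T(u)\ge K\eta$, the latter bound holds in both cases.

Split $h$ into $n$ pieces by Lemma 4. One piece has $t$-value at most $P\Delta/n\le\eta/4$. Add further terms of $h$ to it, one at a time, to obtain a subsequence $h'$ with
$$\tau+P^2\le t(\hat h')\le\tau+2P^2 .$$
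By short representations, $\hat h'+\hat y_1+\dots+\hat y_k-\gamma=\hat z$ for some $z$ of length at most $6P^2$.

Put $u'=h'y_1\cdots y_k$ and $x=za$, omitting $a$ if it is zero. Then $x\equiv u'$ and $\bar x_i\le7P^2w_i$. We check the hypothesis of (E3).

- *Large $i$.* The sequence $u'$ contains a piece of the heavy part and a piece of the light part. So $\rho_i\ge b_i/n-4>\bar x_i$.
- *Small $i$.* By (4), $\bar z_i\le\bar h'_i\le\bar u'_i$. Since $a\equiv\bar u'-\bar z$, (F1) gives $\bar x_i\le\bar u'_i$.

By (E3), an anchor $i$ of $u$ cannot satisfy $\bar x_i<\rho_i$, so it is small. But then (1) and (4) give
$$\rho_i\ge\bar h'_i=\bar h_i\,\frac{t(\hat h')}{T(u)}>\frac{\delta\eta}{2P}\,w_i>7P^2w_i\ge\bar x_i,$$
a contradiction. ∎

Since $\pi(\lambda)=0$ and $t(\lambda)=|H|>\eta$, the Claim implies
$$T(u)\le T^*(u)<|H|+\eta.\tag{5}$$
The corresponding statements for negative solutions follow by symmetry.

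### Step 3. The two intervals barely overlap

We show that
$$T_++T_-\le|H|+13\Delta/K.\tag{6}$$
If only one sign occurs, this follows from (5). Otherwise, suppose that a positive $u$ and a negative $v$ have $T(u)+T(v)>|H|+13\Delta/K$. By (4), all elements of $B$ vanish on the small coordinates. So anchors are large, by (1).

With the notation of Step 2, put
$$u'=hy_1\cdots y_l,\qquad \gamma=\hat h+\hat y_1+\dots+\hat y_l-\lambda.$$
Then $\pi(\gamma)$ is the class of $u'$, and
$$-T(v)+13\Delta/K<t(\gamma)<\eta .$$

Form $v_0$ from the heavy part of $v$ by replacing each multiplicity $k$ with $\lfloor(1-5/K)k\rfloor$, which is at least $(1-6/K)k$. Since $T(v)\le2\Delta$ by (5), we get $t(\gamma-\hat v_0)>\Delta/K>\eta$.

Delete terms of $v_0$ one at a time until the remaining sequence $v'$ satisfies $\eta-P<t(\gamma-\hat v')\le\eta$. This is possible because $t(\gamma)<\eta$. By short representations, $\gamma-\hat v'=\hat z$ with $z$ of length at most $3\eta$. Then $x=v'z$ is congruent to $u'$, and (2) gives
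$$\bar x\le(1-5/K)b+(3/K)b=(1-2/K)b .$$

On small coordinates, $\bar x_i=0$. On large coordinates,
$$\rho_i\ge b_i-n_0(b_i/n+2)>(1-2/K)b_i\ge\bar x_i .$$
By (E3), $u$ has no large tight coordinate. But its anchors are large. This proves (6).

### Step 4. One generator dominates

Consider the elements $\gamma\in\Gamma$ with
$$t(\gamma)\in[\eta,\,T_+-\eta]\cup[-T_-+\eta,\,-\eta].$$
By Lemma 9(2), there are at least $T_++T_--4\eta-2\mu$ of them. By Step 2, their images lie in $H\setminus A$. By (6), after discarding $O(\Delta/K)$ of them, their $t$-values lie in a half-open interval of length $|H|$. There $\pi$ is injective. So $|H\setminus A|\ge T_++T_--O(E)$.

Put $\kappa_\pm=\sum_i\max_{a\in B_\pm}a_i/|t_a|$, with value $0$ if $B_\pm$ is empty. Each significant $i$ is tight for some $u\in\mathcal U$. For the sign of that $u$,
$$b_i\le\delta\Delta w_i+T_\pm\max_{a\in B_\pm}a_i/|t_a| .$$
Summing over $i$, we obtain
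$$T_++T_--O(E)\le|H\setminus A|\le N\le|b|\le\kappa_+T_++\kappa_-T_-+O(E).\tag{7}$$

By Lemma 10, $\kappa_\pm\le1$. Hence $N-|H\setminus A|=O(E)$, and Lemma 7 forces $H=G$. We also get
$$(1-\kappa_\pm)T_\pm=O(E),\qquad T_++T_-\ge\Delta/10.$$
By Lemma 10, some $\alpha\in B$ has $|t_\alpha|=1$. Changing signs if necessary, assume $t_\alpha=1$. Then $\mu=1$, $\Gamma=\mathbb Z\hat\alpha$, and $\alpha$ generates $G$.

All coordinates of $\alpha$ are positive, because none is unused. So $\{-\alpha\}$ has mass $d-1\ge2$ and is not in $A$. By Lemma 10, $\kappa_-\le0.99$, and therefore $T_-=O(E)$.

Any other $a\in B_+$ would satisfy $a\equiv t_a\alpha$ with $2\le t_a\le P$. This contradicts (E2) for a solution in which $\alpha$ is heavy. So $B_+=\{\alpha\}$, and $m:=T_+$ is the multiplicity of $\alpha$ in some extremal solution $u$. By (7), $N\le m+O(E)$.

Put $q=\Delta-m$. By (E2), the $m$ classes $0,2\alpha,3\alpha,\dots,m\alpha$ are not in $A$. Every $a\in A\setminus\{\alpha\}$ therefore has the form
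$$a=\{-s_a\alpha\},\qquad2\le s_a\le q-1 .$$
The $c-1$ integers $s_a$ are distinct, so their maximum $s$ satisfies $c\le s<q$. Lemma 8 gives
$$N\ge m+10^{-6}(q-1).\tag{8}$$
Consequently $q=O(E)$.

### Step 5. The exact count

An extremal solution containing some $a\ne\alpha$ has fewer than $s_a$ copies of $\alpha$, by (E2). Thus $u=\alpha^m$. In particular $b\equiv-q\alpha$ and $b\ge m\alpha$.

If $b=m\alpha$, then $|b|=\Delta-q<N$, contrary to assumption. So the slack set $I=\{i:b_i>m\alpha_i\}$ of $u$ is nonempty. Then $\widetilde H_{-1}(C_b;\Bbbk)=0$, so $j\ge1$.

For a sequence $y$, let $\phi(y)$ be the sum of $s_a$ over its terms $a\ne\alpha$. Call $y$ *economical* if $\phi(y)<2q$ and $y$ has fewer than $q$ copies of $\alpha$.

*We claim that every extremal solution $v\ne u$ is economical.*

Such a $v$ contains a term other than $\alpha$, so it has $k<q$ copies of $\alpha$. Also $\phi(v)\equiv q+k\pmod\Delta$. It therefore suffices to rule out $\phi(v)>\Delta$.

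Suppose $\phi(v)>\Delta$. Then $v$ has more than $\Delta/q$ terms other than $\alpha$. If some $b_i<10$, then $0<\alpha_i<10/m$. Each of those terms then has $a_i=1-s_a\alpha_i>\frac12$, giving $b_i>\Delta/(2q)>10$. Hence $b_i\ge10$ for all $i$.

Split the terms of $v$ other than $\alpha$ into four pieces by Lemma 4. Some piece has $\phi$-value at least $q$, so it contains a subsequence $v'$ with $q\le\phi(v')<2q$. The sequence $x=v'\alpha^{\phi(v')-q}$ is congruent to $b$, and for all $i$,
$$\bar x_i\le b_i/4+2+(q/m)b_i<b_i.$$
This contradicts (E1) and proves the claim.

Let $s_0=\min s_a\ge2$. An economical sequence $y$ satisfies
$$\bar y_i\le q\alpha_i+(2q/s_0)w_i<q\alpha_i+q.\tag{9}$$
Put $J=\{i:\alpha_i<2q/\Delta\}$. Since $m-q\ge\Delta/2$, (9) gives
$$\bar y_i<m\alpha_i\qquad(i\notin J).\tag{10}$$
By (E1), each $i\in I$ is tight for an extremal solution other than $u$. Thus $\emptyset\ne I\subseteq J$.

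**Case $|J|\ge2$.** If $s_a\le\Delta/(4q)$, then $a_i=1-s_a\alpha_i>\frac12$ for all $i\in J$. This is impossible because $|a|=1$. So $s_0>\Delta/(4q)$. By (9) and Lemma 6,
$$|b|-m\le\frac{2q\sigma}{s_0}\le\frac{8\sigma q^2}{\Delta}=O\!\left(\frac q{\log^2\Delta}\right).$$
Since $q\ge3$, (8) now gives $|b|<N$, a contradiction.

**Case $I=J=\{i\}$.** Let $a$ be the generator with $s_a=s$, and put $k=\lceil q/s\rceil$. The sequence $y=a^k\alpha^{ks-q}$ is economical and congruent to $b$. By (10), its sum is strictly less than $b$ in every coordinate other than $i$. So (E1) forces $\bar y_i\ge b_i$. Therefore
$$|b|-m=b_i-m\alpha_i\le\bar y_i-m\alpha_i<k\le q-s+1 .$$
The left side is an integer, so $|b|\le m+q-s\le\Delta-c$. Since $j\ge1$, we get $|b|-j<N$. This contradiction proves Theorem 1(2). ∎

## 6. The remaining assertions

**Theorem 1(1).** Delete the unused coordinates. If $c=1$, the variety is a hypersurface of degree $\Delta$, and $\operatorname{reg}\Bbbk[S]=\Delta-1$. If $d=2$, it is an integral nondegenerate curve, and (EG) is the theorem of Gruson, Lazarsfeld and Peskine [GLP]. Part (2) covers every other case. ∎

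**Sharpness.** Hypersurfaces attain the first bound. For the second, let $\Delta=2n+1\ge5$ and
$$A=\{\alpha,a\},\qquad\alpha=(n,n,1)/\Delta,\qquad a=(1,1,\Delta-2)/\Delta\equiv-2\alpha .$$
The third coordinate of $(\Delta-3)\alpha$ is smaller than that of $a$. Since $\alpha$ has order $\Delta$, the only expression of $(\Delta-3)\alpha$ in $S$ uses $\Delta-3$ copies of $\alpha$. It is therefore a minimal generator of $\Bbbk[S]$ over $R$, and $\operatorname{reg}\Bbbk[S]\ge\Delta-3=\Delta-c-1$.

**Corollary 2.** Each used coordinate is a nontrivial character of $G$, so its fractional part has mean at least $1/4$ on $G$. Every class is a sum of fewer than $\Delta$ elements of $A$, so its fractional part has mass less than $\Delta$. Hence $d<4\Delta$. Since $A\subset\Delta^{-1}\mathbb Z^d\cap[0,1)^d$, only finitely many $A$ have $\Delta<\Delta_0$. ∎

**Corollary 3.** In barycentric coordinates, $X$ gives a configuration with $d=D+1$, $\Delta=V$ and $c=|X|-D-1$. The monomials of degree $n$ in $\Bbbk[S]$ correspond to the points of $nX$.

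We have $H^0_{\mathfrak m}(\Bbbk[S])=0$. By Theorem 1, all local cohomology of $\Bbbk[S]$ therefore vanishes in degrees $n\ge\Delta-c$. By the Grothendieck–Serre formula, the Hilbert function equals the Hilbert polynomial in these degrees.

The Čech complex identifies $H^1_{\mathfrak m}(\Bbbk[S])$ with the intersection of the localizations at the vertex monomials, modulo $\Bbbk[S]$. Its vanishing in degree $n$ is the stated set identity. ∎
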